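# Nielsen realisation for all deformation spaces of trees, and Kropholler's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finitely generated group and $\mathcal D$ any deformation space of $G$-trees. We prove that every subgroup of $\mathrm{Out}(G)$ that preserves $\mathcal D$ and has a finite orbit in it fixes a point of $\mathcal D$. This follows from a general theorem which turns a system of walls with bounded wall stabilisers into a tree with the same bounded subgroups. The same theorem proves Kropholler's conjecture on almost invariant subsets of finitely generated groups. The proof is an induction on the Cantor–Bendixson rank of the coboundary of a cut.

## 1. Introduction

Let $G$ be a finitely generated group. A *deformation space* $\mathcal D$ is the set of all minimal metric simplicial $G$-trees with a given family of elliptic subgroups, up to equivariant isometry [Fo, GL1]. Its quotient by scaling is $P\mathcal D$. The group $\mathrm{Out}(G)$ acts on $G$-trees by precomposition, and $\mathrm{Out}(\mathcal D)$ denotes the stabiliser of $\mathcal D$. This action preserves the volume of the quotient graph, so a tree has the same stabiliser in $\mathcal D$ and in $P\mathcal D$.

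### Previous results

Culler, Khramtsov and Zimmermann proved that every finite subgroup of $\mathrm{Out}(F_n)$ fixes a point of Outer space. This has been extended in three directions.

1. **Locally finite trees.** Suppose that $G$ acts irreducibly and cocompactly on a locally finite tree with virtually polycyclic stabilisers, and let $\mathcal D$ be the deformation space of this tree. Clay [Cl] proved that a subgroup of $\mathrm{Out}(G)=\mathrm{Out}(\mathcal D)$ fixes a point if it is commensurable with a *polycyclic* subgroup that fixes a point. Spaces of locally finite trees are studied further in [GL1, §8]. Their edge groups are commensurated, which is what allows Clay to use the splitting theorem of Dunwoody and Roller [DR].

2. **Finite solvable groups.** Guirardel and Levitt [GL1, Corollary 8.4] proved that a finite *solvable* subgroup of $\mathrm{Out}(\mathcal D)$ has a fixed point, for irreducible $\mathcal D$ satisfying an additional hypothesis such as being non-ascending. Their argument needs a finite-dimensional model of $\mathcal D$.

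3. **Free products.** Hensel and Kielak [HK] proved that finite groups of outer automorphisms have fixed points in the outer space of a free product. Here the edge groups are *trivial*.

### New results

We remove all these restrictions, both on the trees and on the acting group.

**Theorem A.** *Let $G$ be a finitely generated group, $\mathcal D$ any deformation space of $G$-trees, and $H$ any subgroup of $\mathrm{Out}(\mathcal D)$. If $H$ has a finite orbit in $\mathcal D$, then $H$ fixes a tree in $\mathcal D$. This tree can be chosen so that each of its edge stabilisers fixes an edge in every tree of $\mathcal D$.*

Thus having a fixed point is a commensurability invariant of subgroups of $\mathrm{Out}(\mathcal D)$, and every finite subgroup has a fixed point. The trees need not be locally finite or irreducible. Their stabilisers, and $H$ itself, need not be finitely generated.

By the last sentence of Theorem A, the result also holds when edge groups are restricted to a class closed under taking subgroups. For example, let $G$ be finitely presented and let $\mathcal A$ be an $\mathrm{Aut}(G)$-invariant class of this kind. The JSJ trees over $\mathcal A$ form a nonempty $\mathrm{Out}(G)$-invariant restricted deformation space [GL2]. So every finite subgroup of $\mathrm{Out}(G)$ fixes a JSJ tree over $\mathcal A$.

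We derive Theorem A from a result about walls. Let a group $\Gamma$ act on a nonempty set $X$.

* A *cut* is a subset $A\neq\emptyset,X$. Its complement is written $A^*$.
* A subset $A$ *separates* a set, or a pair of points, if that set meets both $A$ and $A^*$.
* Cuts $A,B$ *cross* if $A\cap B$, $A\cap B^*$, $A^*\cap B$ and $A^*\cap B^*$ are all nonempty.
* A *wall system* is a $\Gamma$-invariant set $\mathcal W$ of cuts, closed under complementation and *with finitely many orbits*, such that
$$d_{\mathcal W}(x,y)=\#\{A\in\mathcal W: x\in A,\ y\notin A\}$$
is finite for all $x,y\in X$.

The function $d_{\mathcal W}$ is an invariant pseudometric. A subgroup is *$\mathcal W$-bounded* if one, equivalently each, of its orbits is $d_{\mathcal W}$-bounded.

**Theorem B.** *Let $\Gamma$ act on a connected graph with finitely many orbits of edges, and let $\mathcal W$ be a wall system on its vertex set. Suppose that the stabiliser of each member of $\mathcal W$ is $\mathcal W$-bounded. Then $\Gamma$ acts on a tree such that*

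1. *the elliptic subgroups are exactly the $\mathcal W$-bounded subgroups;*
2. *each edge stabiliser has a finite orbit in $\mathcal W$.*

Theorem B has a second application. For $H\le G$, a subset of $G$ is *$H$-finite* if it is contained in finitely many cosets $Hg$.

**Theorem C (Kropholler's conjecture).** *Let $G$ be finitely generated, $H\le G$ and $A\subset G$. Suppose that $AH=A$, that $A\triangle Ag$ is $H$-finite for all $g\in G$, and that neither $A$ nor $A^*$ is $H$-finite. Then $G$ splits nontrivially over a subgroup commensurable with a subgroup of $H$, and $H$ is elliptic in this splitting.*

For the conjecture, see [NS]. Special cases are due to Kropholler, Dunwoody–Roller, Niblo and Kar–Niblo; see the introduction of [HT]. Hagen and Touikan [HT] proved it when $H$ is finitely generated and the dual cube complex is cocompact. Their panel collapse also gives the analogue of Theorem B for cocompact cube complexes. A general proof of the conjecture was proposed in [Du], but [HT] reports that it is believed to contain a gap. We do not use it. In Theorem B the cube complex dual to $\mathcal W$ need not be cocompact, locally finite or finite-dimensional.

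### Method

The classical theory of cuts [DD] requires finite coboundaries, and ours are usually infinite. We complete the graph so that each coboundary becomes a compact scattered space. Its last nonempty Cantor–Bendixson derivative is a canonical *finite* set of edges. Modulo cuts of lower rank, this finite set can play the role of the coboundary, and we induct on the rank.

The use of corners and minimal cuts is modelled on Dunwoody's work. The passage from $\mathrm{Out}(G)$ to $\mathrm{Aut}(G)$ follows [Cl, GL1]. A cubical approach to realisation for $\mathrm{Out}(F_n)$, due to Hagen and Wilton, is described in [HT].

## 2. Preliminaries

Actions on trees are without inversions; we subdivide when necessary. Stabilisers are denoted by subscripts. The proof of Theorem B uses two published results.

**Cubulation** [Sa, Ni, CN]. A wall system $\mathcal W$ on a $\Gamma$-set $X$ has a dual CAT(0) cube complex $Y$, with a $\Gamma$-action and an equivariant map $X\to Y^0$. Pulling back gives a bijection from the halfspaces of $Y$ to $\mathcal W$, under which crossing corresponds to crossing. The combinatorial metric of $Y$ pulls back to $d_{\mathcal W}$. If no two members of $\mathcal W$ cross, then $Y$ is a tree.

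**The Dicks–Dunwoody theorem** [DD, Theorem II.2.20]. In a connected graph, call a cut of the vertex set *finite* if it separates only finitely many edges, and *tight* if it and its complement span connected subgraphs. There is an automorphism-invariant set of pairwise non-crossing tight finite cuts such that every finite cut is a finite Boolean combination of its members.

We give $\{0,1\}^I$ the product topology. A *Hamming ball* is the set of points differing from a given point in at most $n$ coordinates, for some $n<\infty$. It is compact. For a topological space $Q$, put $Q^{(0)}=Q$, and let $Q^{(r+1)}$ be the set of non-isolated points of $Q^{(r)}$.

**Lemma 2.1.** *A nonempty closed subset $Q$ of a Hamming ball has a last nonempty derived set $Q^{(r)}$, and this set is finite. Consequently, if a group acts on $I$ and one of its orbits in $\{0,1\}^I$ lies in a Hamming ball, then the closure of that orbit contains a finite orbit.*

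*Proof.* In a ball of radius $n$, each point at distance exactly $n$ from the centre is isolated. So $Q^{(1)}$ lies in the concentric ball of radius $n-1$, and inductively $Q^{(n+1)}=\emptyset$. The last nonempty derived set is compact and discrete, hence finite. It is invariant under all homeomorphisms of $Q$. ∎

For a cut $A$ of a $\Gamma$-set, let $[A]$ be the set of translates of $A$ and $A^*$. Call $A$ *tame* if $[A]$ is a wall system, that is, if any two points are separated by only finitely many translates of $A$.

**Lemma 2.2.** *Let $A_1,\dots,A_m$ be tame cuts with pairwise commensurable stabilisers, and let the cut $A$ be a Boolean combination of them. Then $A$ is tame, and $d_{[A]}\le c\sum_j d_{[A_j]}$ for some constant $c$.*

*Proof.* The group $K=\bigcap_j\Gamma_{A_j}$ stabilises $A$ and has finite index in each $\Gamma_{A_j}$. If $gA$ separates $x,y$, then so does some $gA_j$. There are at most $2[\Gamma_{A_j}:K]\,d_{[A_j]}(x,y)$ cosets $gK$ for which $gA_j$ separates $x,y$. ∎

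We will use the following observation several times. If an equivariant map has finite fibres and its domain has finitely many orbits, then its fibres have bounded size.

## 3. Walls with finitely many crossings

**Proposition 3.1.** *Let $\mathcal U$ be a wall system on a nonempty $\Lambda$-set $Z$, in which each member crosses only finitely many others. Then $\Lambda$ acts on a tree such that*

1. *every subgroup with a finite orbit in $Z$ is elliptic;*
2. *every vertex stabiliser is $\mathcal U$-bounded;*
3. *every edge stabiliser has a finite orbit in $\mathcal U$.*

*Proof.* Let $Y$ be the dual cube complex. For $N\subset Y^0$, let $\delta N$ be the set of edges separated by $N$. Two distinct edges dual to the same hyperplane are separated by a hyperplane crossing it. Hence each halfspace is a tight finite cut of $Y^1$. Also, each edge lies in only finitely many squares.

Call two edges *linked* if they lie in a common square. A *block* is a class of the equivalence relation generated by linking. Each block spans a connected subgraph. Since each edge is linked to only finitely many others, edges in the same block have commensurable stabilisers.

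Let $N$ be a tight finite cut. We claim that $\delta N$ is connected under linking. Let $\Delta$ be one of its components. Each square contains an even number of edges of $\delta N$, and either all or none of them lie in $\Delta$. As $Y$ is simply connected, $\Delta=\delta M$ for some $M\subset Y^0$. Since $N$ and $N^*$ are connected, $M$ separates neither of them. Thus $\Delta=\delta N$, proving the claim.

It follows that $\delta N$ lies in one block. It also follows that a given edge is separated by only finitely many tight cuts with coboundary of a given finite size. Therefore $N$ is tame, and $\Lambda_N$ is commensurable with the stabiliser of any edge in its block.

Let $U$ be a halfspace, with $\delta U$ in the block $\beta$. Write $U$ as a Boolean combination of members $N_1,\dots,N_m$ of the Dicks–Dunwoody family of $Y^1$. Retain only those $N_j$ with $\delta N_j\subset\beta$. We claim that $U$ is a Boolean combination of the retained cuts.

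Suppose that no retained cut separates the vertices $x,y$. Join $x,y$ to vertices $x',y'$ of the subgraph spanned by $\beta$, using paths with no edges in $\beta$. Neither $U$ nor any retained cut separates $x,x'$ or $y,y'$. No discarded cut separates $x',y'$, because these vertices are joined by a path in $\beta$. So no $N_j$ separates $x',y'$, and hence neither does $U$. Therefore $U$ does not separate $x,y$. This proves the claim.

Do this for one halfspace in each orbit, and let $\mathcal N$ be the union of the sets $[N_j]$ over all retained cuts. It is a wall system on $Y^0$ without crossings. By Lemma 2.2, the combinatorial metric of $Y$ is at most a constant multiple of $d_{\mathcal N}$.

Take the subdivided tree dual to $\mathcal N$. It receives an equivariant map from $Z$, which gives (1). A vertex stabiliser is $\mathcal N$-bounded, hence has bounded orbits in $Y$, which gives (2). An edge stabiliser preserves a finite nonempty set $\delta N$, and hence a finite nonempty set of halfspaces, which gives (3). ∎

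## 4. The rank of a cut

In Sections 4 and 5 we assume the hypotheses of Theorem B. Let $X$ be the vertex set of the graph, and let $E_0\subset X\times X$ be the set of ordered pairs of adjacent vertices.

### The completion

Map $X$ to $\{0,1\}^{\mathcal W}$ using the characteristic functions of the members of $\mathcal W$. Replacing the graph by its image affects neither the hypotheses nor the conclusion. So we assume $X\subset\{0,1\}^{\mathcal W}$.

Let $V$ be the set of points in the closure of $X$ that are at finite Hamming distance from $X$. Each $W\in\mathcal W$ extends to the clopen subset $\{v:v_W=1\}$ of $V$. In this way $\mathcal W$ becomes a wall system on $V$, with the same bounded subgroups. The word *bounded* on its own will mean $\mathcal W$-bounded.

Closed bounded subsets of $V$ are compact, so Lemma 2.1 gives:

**(V)** A subgroup is bounded if and only if it has a finite orbit in $V$. In that case it has a finite orbit in every nonempty closed subset of $V$ that it preserves.

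From now until the end of Section 5, a *cut of $V$* is always required to be a finite Boolean combination of members of $\mathcal W$. The same applies to members of wall systems on $V$. Such cuts are clopen. Tameness refers to the action on $V$.

Let $E$ be the closure of $E_0$ in $V\times V$; we call its elements edges. For $A\subset V$, let $\delta A$ be the set of edges in $E$ separated by $A$. Let $\partial A\subset X$ be the set of endpoints of the edges in $\delta A\cap E_0$.

**Lemma 4.1.** *Let $A$ be a cut of $V$.*

1. *The set $\partial A$ is nonempty. If $A$ is tame, it consists of finitely many $\Gamma_A$-orbits.*
2. *The set $\delta A$ is open in $E$, compact, and contained in a Hamming ball of $\{0,1\}^{\mathcal W\sqcup\mathcal W}$.*

*Proof.* (1) The nonempty open sets $A$ and $A^*$ both meet the dense set $X$. The graph is connected, so $\partial A\neq\emptyset$. Suppose that $A$ is tame. The set $E_0$ has finitely many orbits, and each edge is separated by finitely many translates of $A$. So there are finitely many $\Gamma$-orbits of pairs $(A',e)$ with $A'\in\Gamma A$ and $e\in\delta A'\cap E_0$. Hence $\delta A\cap E_0$ consists of finitely many $\Gamma_A$-orbits.

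(2) The set $\delta A$ is clopen in $E$. For $W\in\mathcal W$, the group $\Gamma_W$ is bounded by hypothesis, so $\partial W$ is bounded by (1). Thus $\delta W\cap E_0$ lies in a Hamming ball, and so does its closure $\delta W$. In general, $\delta A$ is a closed subset of a finite union of sets $\delta W$. ∎

Since $\delta A$ is open in $E$, we have $(\delta A)^{(r)}=\delta A\cap E^{(r)}$. By Lemma 2.1 we may define
$$\operatorname{rk}A=\max\{r:\delta A\cap E^{(r)}\neq\emptyset\},\qquad F(A)=\delta A\cap E^{(\operatorname{rk}A)}.$$
The set $F(A)$ is finite and nonempty. Let $P(A)\subset V$ be the set of endpoints of its edges. These objects have the following properties.

**(P1)** The assignments $F$ and $P$ are equivariant. They and the rank are unchanged by complementation. The cut $A$ separates the finite set $P(A)$.

**(P2)** If $A$ is tame and $e\in F(A)$, then $\Gamma_A$ and $\Gamma_e$ are commensurable. Indeed, $\Gamma_A$ permutes $F(A)$, and $\Gamma_e$ permutes the finitely many translates of $A$ separating $e$.

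**(P3)** If a cut $A$ has a finite orbit under a subgroup $L$, then $L$ is bounded and has a finite orbit in $\mathcal W$. Indeed, $L$ preserves the finite set $L\cdot P(A)$, and also the finite nonempty set of members of $\mathcal W$ separating it.

**(P4)** Suppose that $\operatorname{rk}A,\operatorname{rk}B\le r$ and $e\in\delta(A\cap B)\cap E^{(r)}$. Then $e$ has an endpoint in $A\cap B$. Moreover, either $\operatorname{rk}A=r$ and $e\in F(A)$, or $\operatorname{rk}B=r$ and $e\in F(B)$. This holds because $\delta(A\cap B)\subset\delta A\cup\delta B$.

### Corners

**Lemma 4.2.** *Let $A,B$ be tame cuts with $P(A)\not\subset B$ and $P(B)\not\subset A$. For any $x,y\in V$, there are only finitely many pairs $(A',B')\in\Gamma\cdot(A,B)$ such that $A'\cap B'$ separates $x,y$. In particular, $A\cap B$ is empty or a tame cut.*

*Proof.* By symmetry, it suffices to count pairs with $x\in A'\cap B'$ and $y\notin A'$. There are finitely many choices of $A'$, since it separates $x,y$. Given $A'$, the cut $B'$ separates $x$ from a point of the finite set $P(A')$. This leaves finitely many choices of $B'$. ∎

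**Lemma 4.3.** *A wall system on $V$ has only finitely many orbits of crossing pairs.*

*Proof.* Suppose that $B$ does not separate $\partial A$ and that $A$ does not separate $\partial B$. After taking complements if necessary, $\partial A\cap B=\partial B\cap A=\emptyset$. Then $A\cap B$ separates no edge of $E_0$, so it is empty by Lemma 4.1(1). Thus $A$ and $B$ do not cross.

It therefore suffices to show that, for fixed $A$, the members $B$ separating $\partial A$ fall into finitely many $\Gamma_A$-orbits. Let $x_1,\dots,x_n$ represent the $\Gamma_A$-orbits in $\partial A$. Such a $B$ separates some point of $\partial A$ from some point of $P(A)$. Since $P(A)$ is $\Gamma_A$-invariant, a $\Gamma_A$-translate of $B$ separates the finite set $\{x_1,\dots,x_n\}\cup P(A)$. Only finitely many members of the wall system do so. ∎

### Minimal cuts

A tame cut $B$ is *minimal* if there is no tame cut $B'$ with $F(B')\subsetneq F(B)$. Translates and complements of minimal cuts are minimal.

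**Lemma 4.4.** *For every tame cut $A$ there are minimal cuts $A_1,\dots,A_m$, of the same rank as $A$, and a constant $c$ such that $d_{[A]}\le c\sum_jd_{[A_j]}$.*

*Proof.* We induct on $|F(A)|$. If $A$ is not minimal, choose a tame $A'$ with $F(A')\subsetneq F(A)$. It has the same rank $r$ as $A$, because $F(A)\subset E^{(r)}\setminus E^{(r+1)}$.

Put $A''=A\triangle A'$. Then $\delta A''=\delta A\triangle\delta A'$, so $A''$ is a cut of rank $r$ with $F(A'')=F(A)\setminus F(A')$. By (P2), $\Gamma_A$ and $\Gamma_{A'}$ are commensurable, so $A''$ is tame by Lemma 2.2. By (P2) again, $\Gamma_{A''}$ is commensurable with both. Lemma 2.2 applied to $A=A'\triangle A''$ gives $d_{[A]}\le c(d_{[A']}+d_{[A'']})$. Now apply the inductive hypothesis to $A'$ and $A''$. ∎

**Lemma 4.5.** *Let $B$ be a minimal cut of rank $r$, and let $A$ be a tame cut. Suppose that either*

* *$\operatorname{rk}A<r$, or*
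* *$\operatorname{rk}A=r$ and $B$ does not separate $P(A)$.*

*Then $A$ does not separate $P(B)$.*

*Proof.* Replacing $B$ by $B^*$ if necessary, assume that $P(A)\not\subset B$. In the second case this means that $P(A)\cap B=\emptyset$.

No edge of $F(B)$ is separated by $A$. Indeed, such an edge would force $\operatorname{rk}A=r$ and would lie in $F(A)$, so $B$ would separate $P(A)$. Together with (P4), this gives
$$\delta(A\cap B)\cap E^{(r)}=\{e\in F(B):\text{both endpoints of $e$ lie in $A$}\}.$$
Suppose that $A$ separates $P(B)$. Then the right-hand side is a nonempty proper subset of $F(B)$. So $A\cap B$ is a cut with $F(A\cap B)\subsetneq F(B)$. It is tame by Lemma 4.2, contradicting the minimality of $B$. ∎

## 5. Proof of Theorem B

For $L\le\Gamma$, call an $L$-tree *admissible* if every bounded subgroup of $L$ is elliptic and every edge stabiliser has a finite orbit in $\mathcal W$. A single point is admissible. By (P3), the edge stabilisers of an admissible tree are bounded.

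Admissible trees can be refined in the usual way. Let $T$ be an admissible $\Gamma$-tree, and for one vertex $v$ in each orbit let $S_v$ be an admissible $\Gamma_v$-tree. Equivariantly replace each $v$ by $S_v$, attaching each incident edge $e$ to a vertex of $S_v$ fixed by the bounded group $\Gamma_e$. The resulting $\Gamma$-tree is admissible: a bounded subgroup fixes a vertex of $T$, and then fixes a vertex of the tree replacing it. Its vertex stabilisers are conjugates of the vertex stabilisers of the trees $S_v$.

Theorem B is the case $\mathcal F=\mathcal W$ of the following proposition.

**Proposition 5.1.** *For every wall system $\mathcal F$ on $V$, there is an admissible $\Gamma$-tree with $\mathcal F$-bounded vertex stabilisers.*

*Proof.* We induct on the largest rank $r$ of a member of $\mathcal F$, which exists because there are finitely many orbits. The induction starts with the empty system, for which we put $r=-1$ and take a single point.

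Write $\mathcal F=\mathcal F_0\sqcup\mathcal C$, where $\mathcal C$ consists of the members of rank $r$. By Lemma 4.4, we may assume that all members of $\mathcal C$ are minimal.

**Step 1: two wall systems of lower rank.** Let $\mathcal F_1$ consist of the sets $A\cap B$ and their complements, where $A,B\in\mathcal C$ cross and
$$P(A)\cap B=P(B)\cap A=\emptyset.$$
By Lemmas 4.2 and 4.3, $\mathcal F_1$ is a wall system. By (P4), its members have rank less than $r$.

Let $\mathcal P$ be the set of crossing pairs $(A,C)\in\mathcal C\times\mathcal F_1$ such that
$$P(A)\cap C=\emptyset\quad\text{and}\quad P(C)\not\subset A.$$
It has finitely many orbits, by Lemma 4.3 applied to $\mathcal C\cup\mathcal F_1$. Let $\mathcal F_2$ consist of the sets $A\cap C$, for $(A,C)\in\mathcal P$, and their complements. By Lemma 4.2 and (P4), this is also a wall system whose members have rank less than $r$. Lemma 4.2 shows, in addition, that the map $\mathcal P\to\mathcal F_2$ given by $(A,C)\mapsto A\cap C$ has finite fibres. Let $c$ bound their size.

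Apply the inductive hypothesis to $\mathcal F_0\cup\mathcal F_1\cup\mathcal F_2$, and let $L$ be a vertex stabiliser of the resulting tree. Then $L$ is $\mathcal F_i$-bounded for $i=0,1,2$. By refinement, it suffices to find an admissible $L$-tree with $\mathcal C$-bounded vertex stabilisers.

If $L$ is bounded, it has a finite orbit in $V$. It is then $\mathcal C$-bounded, and a single point will do. So assume that $L$ is unbounded. By (P3), it has no finite orbit in $\mathcal F_1$.

**Step 2: inner and outer cuts.** Let $\pi:V\to\{0,1\}^{\mathcal F_1}$ be the continuous equivariant map given by characteristic functions. Fix $x\in V$. The orbit $L\pi(x)$ lies in a Hamming ball, so its closure contains a finite $L$-orbit by Lemma 2.1. The coordinates at which the points of this finite orbit disagree form a finite $L$-invariant subset of $\mathcal F_1$. This subset must be empty. Hence $L$ fixes a point $p$ in the closure of $\pi(V)$, at finite Hamming distance from $\pi(x)$.

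Call $D\in\mathcal F_1$ a *branch* if $p_D=0$. Exactly one of $D,D^*$ is a branch, and $L$ permutes the branches. Each $v\in V$ lies in only finitely many branches, because $\pi(v)$ is at finite Hamming distance from $p$. The set of points lying in no branch is
$$Z=\pi^{-1}(p).$$
It is closed and $L$-invariant, but may be empty.

Let $A\in\mathcal C$. By Lemma 4.5, no member of $\mathcal F_1$ separates $P(A)$. So either $P(A)\subset Z$, and we call $A$ *inner*, or $P(A)$ is contained in a branch, and we call $A$ *outer*. Counting the two types separately writes $d_{\mathcal C}$ as a sum of $L$-invariant pseudometrics:
$$d_{\mathcal C}=d_{\rm in}+d_{\rm out}.$$

**Step 3: the orbits of $L$ are $d_{\rm out}$-bounded.** For each of the finitely many branches containing $x$, choose a point outside that branch. Together with $x$, these points form a finite set $M$ that is contained in no branch. Let $n$ be the number of members of $\mathcal C$ separating $M$. For each $g\in L$, the set $gM$ is also contained in no branch and is separated by $n$ members of $\mathcal C$.

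Let $A$ be an outer cut that separates $x,gx$ but separates neither $M$ nor $gM$. Choose a branch $D\supset P(A)$, and put $C=D^*$. There are $y,y'\in M$ with $y,gy'\in C$, and $A$ separates $y,gy'$. As $A$ also separates $P(A)\subset C^*$, the cuts $A$ and $C$ cross.

Replacing $A$ by $A^*$ if necessary, we have $P(C)\not\subset A$. Then $(A,C)\in\mathcal P$, and $A\cap C$ separates $y,gy'$. Distinct pairs $\{A,A^*\}$ give distinct elements of $\mathcal P$. Therefore
$$d_{\rm out}(x,gx)\le 2n+2c\sum_{y,y'\in M}d_{\mathcal F_2}(y,gy').$$
The right-hand side is bounded independently of $g\in L$, because $L$ is $\mathcal F_2$-bounded.

**Step 4: the inner cuts.** If there are no inner cuts, then $L$ is $\mathcal C$-bounded by Step 3, and a single point will do. Otherwise $Z\neq\emptyset$. Let $\Lambda=\Gamma_p$. This group contains $L$ and preserves $Z$.

If $A$ and $gA$ are both inner, then $g$ sends a point of $Z$ into $Z$, so $g\in\Lambda$. Hence the inner cuts form finitely many $\Lambda$-orbits. Each inner cut $A$ separates $Z$, since $P(A)\subset Z$. Thus
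$$\mathcal U=\{A\cap Z:A\text{ is inner}\}$$
is a wall system on the $\Lambda$-set $Z$. The map $A\mapsto A\cap Z$ on inner cuts has finite fibres, because all cuts in one fibre separate a common pair of points. The fibres therefore have bounded size, and $d_{\rm in}\le c'd_{\mathcal U}$ on $Z$ for some constant $c'$.

We claim that if $A,B$ are inner and $A\cap Z$ crosses $B\cap Z$ in $Z$, then $B$ separates $P(A)$. Suppose not. By Lemma 4.5, $A$ does not separate $P(B)$ either. After taking complements if necessary, $P(A)\cap B=P(B)\cap A=\emptyset$. Since $A$ and $B$ cross, $A\cap B\in\mathcal F_1$. This set misses $P(A)\subset Z$, and no member of $\mathcal F_1$ separates $Z$. Hence $A\cap B\cap Z=\emptyset$, a contradiction.

Since $P(A)$ is finite, the claim shows that each member of $\mathcal U$ crosses only finitely many others. Take the $\Lambda$-tree given by Proposition 3.1, and restrict the action to $L$. We check that it has the required properties.

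* A bounded subgroup of $L$ has a finite orbit in $Z$ by (V), so it is elliptic.
* An edge stabiliser has a finite orbit in $\mathcal U$, hence in $\mathcal C$, and hence in $\mathcal W$ by (P3).
* A vertex stabiliser is $\mathcal U$-bounded, so its orbits in $Z$ are $d_{\rm in}$-bounded. They are $d_{\rm out}$-bounded by Step 3. It is therefore $\mathcal C$-bounded.

This completes the induction, and the proof of Theorem B. ∎

## 6. Proof of Theorem A

We first record two consequences of Theorem B. Cube complexes carry the combinatorial metric.

**Corollary 6.1.** *Let $\Gamma$ act on a CAT(0) cube complex $Y$. Suppose that $\Gamma$ is generated by a vertex stabiliser together with a finite set, and that every hyperplane stabiliser has bounded orbits. Then $\Gamma$ acts on a tree whose elliptic subgroups are exactly the subgroups with bounded orbits in $Y$.*

*Proof.* Write $\Gamma=\langle\Gamma_x,\Sigma\rangle$ with $\Sigma$ finite. The graph with vertex set $X=\Gamma x$ and edges $\{gx,gsx\}$, for $g\in\Gamma$ and $s\in\Sigma$, is connected and has finitely many orbits of edges.

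Each halfspace separating $X$ separates one of these edges, so such halfspaces form finitely many orbits. Their intersections with $X$ form a wall system $\mathcal W$. The map from these halfspaces to $\mathcal W$ has finite fibres, hence fibres of bounded size. So $d_{\mathcal W}$ is bi-Lipschitz equivalent to the metric of $Y$ on $X$. Also, the stabiliser of a member of $\mathcal W$ has a finite-index subgroup stabilising a hyperplane, so it is $\mathcal W$-bounded. Apply Theorem B. ∎

The next statement replaces Clay's theorem on promoting splittings from a finite-index subgroup.

**Corollary 6.2.** *Let $\Gamma_0$ be a normal subgroup of finite index in $\Gamma$, acting on a tree $T$. Suppose that $\Gamma_0$ is generated by a vertex stabiliser together with a finite set. Suppose also that the family of elliptic subgroups of $\Gamma_0$ is invariant under conjugation by $\Gamma$. Then there is a $\Gamma$-tree in which a subgroup of $\Gamma_0$ is elliptic if and only if it is elliptic in $T$.*

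*Proof.* Let $t_1,\dots,t_k$ be coset representatives. Let $T_i$ be the tree $T$ with $g\in\Gamma_0$ acting as $t_igt_i^{-1}$. By hypothesis, every $T_i$ has the same elliptic subgroups as $T$.

The diagonal action of $\Gamma_0$ on $Y=T_1\times\dots\times T_k$ extends to a cubical action of $\Gamma$ that permutes the factors. Explicitly, evaluation at the $t_i$ identifies $Y$ with the set of $\Gamma_0$-equivariant maps $f:\Gamma\to T$, on which $\Gamma$ acts by $(gf)(h)=f(hg)$.

A subgroup of $\Gamma_0$ that is elliptic in $T$ fixes a vertex of $Y$. Conversely, a subgroup of $\Gamma_0$ with bounded orbits in $Y$ is elliptic in $T$. In particular, $\Gamma$ is generated by the stabiliser of a vertex of $Y$ and a finite set.

A hyperplane stabiliser has a finite-index subgroup that lies in $\Gamma_0$ and fixes an edge of some $T_i$. That subgroup fixes a vertex of $Y$, so the hyperplane stabiliser has bounded orbits. Apply Corollary 6.1. ∎

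*Proof of Theorem A.* Let $T\in\mathcal D$ have a finite $H$-orbit. If $T$ is a point or a line, then $P\mathcal D$ is a single point [GL1, Proposition 3.10], and there is nothing to prove.

Otherwise $T$ is the union of the axes of the hyperbolic elements of $G$, and there are at least two distinct axes. So there are triples $\mathbf a=(a_1,a_2,a_3)$ of hyperbolic elements with distinct attracting ends. For any such triple, let $m(\mathbf a)\in T$ be the centre of the tripod spanned by these three ends.

Let $H_0$ be the kernel of the action of $H$ on the orbit of $T$. Let $\Gamma$ and $\Gamma_0$ be the preimages of $H$ and $H_0$ in $\mathrm{Aut}(G)$. Then $\Gamma_0$ is normal and of finite index in $\Gamma$.

**The action of $\Gamma_0$ on $T$.** For each $\varphi\in\Gamma_0$ there is an isometry $h_\varphi$ of $T$ with $h_\varphi(gx)=\varphi(g)h_\varphi(x)$. It is unique. Indeed, an isometry commuting with $G$ fixes $m(\mathbf a)$, hence fixes its $G$-orbit pointwise, and hence is the identity by minimality.

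Thus $\Gamma_0$ acts isometrically on $T$, with conjugation by $g$ acting as $g$. The action preserves the set of branch points, so it is simplicial for a suitable simplicial structure. It satisfies
$$\varphi\cdot m(\mathbf a)=m(\varphi(\mathbf a)).$$
The finitely generated group $\mathrm{Inn}(G)$ has finitely many orbits of vertices. Hence $\Gamma_0$ is generated by a vertex stabiliser and a finite set.

**Invariance of the elliptic subgroups.** Let $\psi\in\Gamma$. Trees in the same deformation space are equivariantly quasi-isometric ([Fo]; see [GL1, Theorem 3.8]). Since $\psi$ preserves $\mathcal D$, there is a quasi-isometry $f:T\to T$ with $f(gx)=\psi(g)f(x)$.

The bijection of ends induced by $f$ sends the attracting end of a hyperbolic element $g$ to that of $\psi(g)$. By stability of quasi-geodesics, there is a constant $\kappa$ such that
$$d\bigl(f(m(\mathbf a)),\,m(\psi(\mathbf a))\bigr)\le\kappa$$
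for all triples $\mathbf a$ as above.

Fix one triple $\mathbf a$, and let $K\le\Gamma_0$ be elliptic. For $\varphi\in K$, the point
$$(\psi\varphi\psi^{-1})\cdot m(\psi(\mathbf a))=m(\psi\varphi(\mathbf a))$$
is within $\kappa$ of $f(\varphi\cdot m(\mathbf a))$. The orbit $K\cdot m(\mathbf a)$ is bounded. So $\psi K\psi^{-1}$ has a bounded orbit and is elliptic.

**The fixed tree.** Corollary 6.2 now gives a $\Gamma$-tree on which $G$, acting through $\mathrm{Inn}(G)$, has the same elliptic subgroups as on $T$. Let $S$ be its unique minimal $G$-invariant subtree, with edges of length one. Then $S\in\mathcal D$. Since $\mathrm{Inn}(G)$ is normal in $\Gamma$, the subtree $S$ is $\Gamma$-invariant. Each $\psi\in\Gamma$ acts on $S$ by an isometry satisfying $\psi\cdot(gx)=\psi(g)(\psi\cdot x)$. Hence $H$ fixes $S$.

**Edge stabilisers.** Let $\mathcal A$ be the family of subgroups of $G$ that fix an edge in every tree of $\mathcal D$. It is $\Gamma$-invariant. Collapse $G$-orbits of edges of $S$ for as long as it is possible to remain in $\mathcal D$. This yields a reduced tree $R\in\mathcal D$.

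An equivariant map from $R$ to any tree of $\mathcal D$ sends the endpoints of each edge to distinct points [GL1, Remark 3.7]. So all edge stabilisers of $R$ lie in $\mathcal A$.

Let $S'$ be obtained from $S$ by collapsing exactly those edges whose $G$-stabiliser is not in $\mathcal A$. There are collapse maps $S\to S'\to R$, so $S'\in\mathcal D$. The action of $\Gamma$ descends to $S'$. Thus $H$ fixes $S'$, and its edge stabilisers lie in $\mathcal A$. ∎

## 7. Proof of Theorem C

Fix a finite symmetric generating set $\Sigma$ of $G$. The group $G$ acts freely on the left on the oriented edges $(g,gs)$ of its Cayley graph. Each $A\triangle As^{-1}$ is $H$-finite, so the edges separated by $A$ lie in finitely many $H$-orbits.

**Choosing a cut.** We have not assumed that $HA=A$, so we first replace $A$ by a more convenient set. Call two elements of $G$ equivalent if no set $hA$, with $h\in H$, separates them. Every equivalence class is invariant under right multiplication by $H$, and $H$ permutes the classes on the left.

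The edges joining distinct classes form finitely many $H$-orbits, and every class meets such an edge. So there are finitely many $H$-orbits of classes. Since $A$ is a union of classes and is not $H$-finite, some class $U\subset A$ is not $H$-finite. Neither is $U^*\supset A^*$.

Put $J=\{h\in H:hU=U\}$. If two edges leaving $U$ are in the same $H$-orbit, they are in the same $J$-orbit. So the edges separated by $U$ form finitely many $J$-orbits.

**Applying Theorem B.** It follows that, for any edge of the Cayley graph, and hence for any pair of elements of $G$, there are only finitely many cosets $gJ$ such that $gU$ separates that pair. Therefore $U$ is tame, and $J$ has finite index in $G_U$.

Since $UH=U$, we may regard $\mathcal W=[U]$ as a wall system on $G/H$. This is the vertex set of a connected graph with finitely many orbits of edges, namely the edges $\{gH,gsH\}$. The group $H$ fixes a vertex. Hence $H$, $J$ and $G_U$ are $\mathcal W$-bounded.

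Theorem B gives a $G$-tree $S$ whose elliptic subgroups are the $\mathcal W$-bounded ones. In particular, $H$ is elliptic. Each edge stabiliser has a finite-index subgroup contained in a conjugate of $J\le H$.

**Nontriviality.** Suppose that $G$ is $\mathcal W$-bounded. The cut $gU$ separates $1,x$ exactly when $g^{-1}\in U\triangle Ux^{-1}$. Thus the right translates of $U$, viewed as subsets of $J\backslash G$, lie in a Hamming ball. By Lemma 2.1, some $U'\subset J\backslash G$ differs finitely from $J\backslash U$ and has a finite $G$-orbit.

The coordinates at which the members of this orbit disagree form a finite invariant subset of the infinite transitive $G$-set $J\backslash G$. That subset is empty. So $U'$ is invariant, and is therefore empty or all of $J\backslash G$. Then $U$ or $U^*$ is $J$-finite, and hence $H$-finite, a contradiction.

Thus $G$ fixes no point of $S$. Pass to the minimal subtree and collapse all but one orbit of edges. This gives a nontrivial splitting in which $H$ is elliptic. After conjugation, its edge group is commensurable with a subgroup of $H$. ∎

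## References

[Cl] M. Clay, *A fixed point theorem for deformation spaces of G-trees*, Comment. Math. Helv. 82 (2007), 237–246.

[CN] I. Chatterji and G. Niblo, *From wall spaces to CAT(0) cube complexes*, Internat. J. Algebra Comput. 15 (2005), 875–885.

[DD] W. Dicks and M. J. Dunwoody, *Groups Acting on Graphs*, Cambridge University Press, 1989.

[DR] M. J. Dunwoody and M. A. Roller, *Splitting groups over polycyclic-by-finite subgroups*, Bull. London Math. Soc. 25 (1993), 29–36.

[Du] M. J. Dunwoody, *Structure trees, networks and almost invariant sets*, arXiv:1601.06965.

[Fo] M. Forester, *Deformation and rigidity of simplicial group actions on trees*, Geom. Topol. 6 (2002), 219–267.

[GL1] V. Guirardel and G. Levitt, *Deformation spaces of trees*, Groups Geom. Dyn. 1 (2007), 135–181.

[GL2] V. Guirardel and G. Levitt, *JSJ decompositions of groups*, Astérisque 395 (2017).

[HK] S. Hensel and D. Kielak, *Nielsen realisation by gluing: limit groups and free products*, Michigan Math. J. 67 (2018); arXiv:1601.02187.

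[HT] M. F. Hagen and N. W. M. Touikan, *Panel collapse and its applications*, Groups Geom. Dyn. 13 (2019); arXiv:1712.06553.

[Ni] B. Nica, *Cubulating spaces with walls*, Algebr. Geom. Topol. 4 (2004), 297–309.

[NS] G. Niblo and M. Sageev, *The Kropholler conjecture*, in *Guido's Book of Conjectures*, Enseign. Math. 54 (2008).

[Sa] M. Sageev, *Ends of group pairs and non-positively curved cube complexes*, Proc. London Math. Soc. (3) 71 (1995), 585–617.
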